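\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\let\phi\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Nucleation and growth for the Fisher-KPP equation with slowly decaying initial data in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of the Fisher-KPP equation with slowly decaying initial data accelerate. In homogeneous and periodic media their position and profile are known precisely, and each location is filled according to a logistic law. We solve the corresponding problem for a Poissonian medium in every dimension $d$, and find a different mechanism. On the scale $t/(\log t)^{1+2/d}$, the solution converges in law to a Kolmogorov-Johnson-Mehl process of balls that nucleate at random and grow at constant speed. This locates the averaged level sets, shows that the averaged profile is a Gompertz curve, and gives a Gumbel law for the time at which a distant point is invaded. The main ingredient is a ratio limit theorem for Lifshitz tails. It also yields, in every dimension, Gumbel laws for the principal eigenvalue of a Poissonian Schr\"odinger operator in a large box and for the logarithm of the quenched survival probability of Brownian motion among soft obstacles.
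\end{abstract}

\section{Introduction}

This paper concerns the large time behavior of the Fisher-KPP equation
\begin{equation}\label{e_kpp}
\begin{cases}
u_t=\Delta u+f(x,u), & t>0,\ x\in\R^d,\\
u(0,x)=u_0(x), & x\in\R^d,
\end{cases}
\end{equation}
when $f$ depends randomly on $x$ and $u_0$ decays more slowly than every exponential. As in \cite{Fisher,KPP}, $u$ is the density of a population, and $f_u(x,0)$ is its growth rate at the point $x$ when it is rare.

Hamel and Roques \cite{HamelRoques} discovered that such data produce accelerating solutions, which no traveling wave describes. Henderson \cite{Henderson} found the precise description for homogeneous and periodic media on the line. On each period cell, $u$ is close to a time shift of one global-in-time solution of the periodic problem, and the cells on which $u$ has mean $m$ are located near
\begin{equation}\label{e_periodic}
u_0^{-1}\big(c_me^{-f_0t}\big).
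\end{equation}
Here $f_0$ is the periodic principal eigenvalue of $\partial_{xx}+f_u(x,0)$, and the constant $c_m$ depends on the whole nonlinearity. The reason is that $u_0$ is nearly constant far away, and all cells amplify it at the same rate. Liang, Xu and Zhou \cite{LXZ} recently estimated the level sets in almost periodic media in terms of a generalized principal eigenvalue.

In a random medium, different places amplify $u_0$ at different rates, and the best rates occur only in rare regions. Our aim is to determine what replaces \eqref{e_periodic} and the logistic profile. We do this in every dimension, for a habitat damaged by unfavorable patches with Poisson distributed centers. The population first saturates in large clearings free of patches, and invades the rest of space from there. We identify the law of the resulting pattern. The constant $c_m$ is replaced by a factor of size $\exp\{c_*t/(\log t)^{2/d}\}$, up to lower order terms in the exponent. The level $m$ enters the exponent at order $t/(\log t)^{1+2/d}$, through an explicit function that does not depend on the nonlinearity.

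The main difficulty is spectral. We need the law of the best growth rate in a large region on the scale of its fluctuations. For $d\ge2$ this scale is far below the error in the known asymptotics of Lifshitz tails. We avoid improving these asymptotics, and compute the \emph{ratio} of two nearby tail probabilities by dilating the medium.

\section{Main results}\label{s_results}

Let $\omega$ be a Poisson point process on $\R^d$ of intensity $\nu>0$. Let $W:[0,\infty)\to[0,1)$ be non-increasing, with $W\ge w_0>0$ on $[0,a_0]$ and $W=0$ on $[a_1,\infty)$, where $0<a_0<a_1$. The growth rate is $1-V$, where
\begin{equation}\label{e_V}
V(x)=W(\dist(x,\omega)).
\end{equation}
For example, it may equal a constant in $(0,1)$ on the balls of a fixed radius around the points of $\omega$, and $1$ elsewhere. We assume that $f$ is jointly measurable in $(\omega,x,u)$ and uniformly Lipschitz in $u$, that $f(x,1)=0$, and that, for some deterministic $c_0,M,\gamma>0$,
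\begin{equation}\label{e_f}
\max\big\{c_0u(1-u),\ (1-V(x))u-Mu^{1+\gamma}\big\}\le f(x,u)\le(1-V(x))u\qquad\text{for }u\in[0,1].
\end{equation}
The model case is $f=(1-V(x))u(1-u)$.

The initial datum $u_0:\R^d\to(0,1]$ is deterministic and measurable. We assume that for every $\epsilon>0$ there is $C_\epsilon$ such that
\begin{equation}\label{e_slow}
|\log u_0(x)-\log u_0(y)|\le\epsilon|x-y|+C_\epsilon\qquad\text{for all }x,y\in\R^d.
\end{equation}
This holds for $(1+|x|)^{-\alpha}$ with $\alpha>0$, for $e^{-|x|^\alpha}$ with $0<\alpha<1$, and for the front-like data obtained by replacing $|x|$ with $\max\{x_1,0\}$.

All our limits are built from a Poisson process $\{(y_i,s_i)\}$ on $\R^d\times\R$ of intensity $e^s\,dy\,ds$. Define
\begin{equation}\label{e_limit}
\cT(y)=\min_i\,\big(s_i+|y-y_i|\big).
\end{equation}
If a ball is born at $y_i$ at time $s_i$ and grows at unit speed, then $\cT(y)$ is the time at which $y$ is first covered. This is the crystallization model of Kolmogorov \cite{Kolmogorov} and of Johnson and Mehl \cite{JM}, with an exponentially increasing rate of nucleation. Writing $v_d$ for the volume of the unit ball, we have $\int e^{-|y|}dy=d!\,v_d$, so
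\begin{equation}\label{e_gompertz}
\PP(\cT(y)\le s)=\Gamma(s):=1-\exp(-d!\,v_d\,e^s).
\end{equation}

\subsection{The linear problem}

Let $\lambda(D)$ be the principal Dirichlet eigenvalue of $-\Delta+V$ in a bounded open set $D$, and let $\lambda_d$ be that of $-\Delta$ in the unit ball. Set
\[
c_*=\lambda_d\Big(\frac{\nu v_d}{d}\Big)^{2/d},\qquad
\delta_L=\frac{2c_*}{d^2(\log L)^{1+2/d}},\qquad
\Lambda(L)=\inf\Big\{E:\PP\big(\lambda((0,L)^d)\le E\big)\ge1-e^{-1}\Big\}.
\]

\begin{thm}\label{p_eigenvalue}
As $L\to\infty$, we have $\Lambda(L)\sim c_*(\log L)^{-2/d}$ and, for any open balls or cubes $D_1,\dots,D_k$,
\[
\Big(\frac{\lambda(LD_j)-\Lambda(L)}{\delta_L}\Big)_{j\le k}\longrightarrow\big(\min\{s_i:y_i\in D_j\}\big)_{j\le k}\qquad\text{in law.}
\]
In addition, for every $A>0$,
\begin{equation}\label{e_tight}
\lim_{K\to\infty}\limsup_{L\to\infty}\PP\Big(\lambda(B_{\rho L})<\Lambda(L)-\big(K+\tfrac\rho3\big)\delta_L\ \text{ for some }0<\rho\le(\log L)^A\Big)=0.
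\end{equation}
\end{thm}

Theorem~\ref{p_eigenvalue} also holds for the additive potentials $\sum_{z\in\omega}W(|x-z|)$; see Remark~\ref{r_additive}.

Next we need the cost of traveling through the medium. Let $X$ be Brownian motion with generator $\Delta$, and let $H_z$ be its hitting time of the closed unit ball centered at $z$. There is a deterministic $\mu\in(0,\sqrt{W(0)}\,]$, Sznitman's Lyapunov exponent, such that almost surely
\begin{equation}\label{e_mu}
\lim_{|z|\to\infty}\frac1{|z|}\log\bE_0\Big[e^{-\int_0^{H_z}V(X_\tau)d\tau};\,H_z<\infty\Big]=-\mu.
\end{equation}
The length scale and the energy that matter at time $t$ are
\begin{equation}\label{e_r}
r(t)=\frac{t\delta_t}{\mu}=\frac{2c_*}{d^2\mu}\,\frac{t}{(\log t)^{1+2/d}},\qquad \Lambda_t=\Lambda(r(t))\sim\frac{c_*}{(\log t)^{2/d}}.
\end{equation}

\begin{thm}\label{p_survival}
Let $Z_t=\bE_0\exp\{-\int_0^tV(X_\tau)d\tau\}$. Then $(\log Z_t+t\Lambda_t)/(\mu r(t))$ converges in law to the Gumbel variable $-\cT(0)$.
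\end{thm}

\subsection{The nonlinear problem}

Define the invasion time of $x$, and a deterministic coordinate across the invasion zone, by
\[
T(x)=\inf\{t>0:u(t,x)\ge1/2\},\qquad s(t,x)=\frac{\log u_0(x)+(1-\Lambda_t)t}{\mu\,r(t)}.
\]
The choice of the level $1/2$ affects $T(x)$ only by a bounded amount; see \eqref{e_spread}. Our main result is the following.

\begin{thm}\label{p_main}
Let $u$ solve \eqref{e_kpp}, and assume \eqref{e_V}, \eqref{e_f} and \eqref{e_slow}. Let $t_n\to\infty$ and $x_n\in\R^d$ be deterministic sequences such that $s(t_n,x_n)\to s\in\R$, and write $r_n=r(t_n)$. Then
\begin{equation}\label{e_main_time}
\Big(\frac{T(x_n+r_ny)-t_n}{\mu r_n}\Big)_{y\in\R^d}\longrightarrow\big(\cT(y)-s\big)_{y\in\R^d}
\end{equation}
in the sense of finite dimensional distributions, and
\begin{equation}\label{e_main_profile}
u(t_n,x_n+r_n\,\cdot\,)\longrightarrow\1_{\{\cT\le s\}}\qquad\text{in law in }L^1_{\rm loc}(\R^d).
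\end{equation}
\end{thm}

Thus $u$ does not flatten. The invasion zone is a mixture of saturated balls and empty space. In the original variables the balls grow at speed $1/\mu$. When $W(0)<1/4$, this exceeds the speed $2$ of fronts in the undamaged habitat, because each ball is pulled by the exponential tail that formed around its nucleus before saturation.

In \cite{Henderson}, the solution is averaged over a period. Here we must average over a length larger than $r(t)$.

\begin{cor}\label{p_average}
In the setting of Theorem~\ref{p_main}, suppose that $\varrho_n/r_n\to\infty$ and that the oscillation of $\log u_0$ on $B(x_n,\varrho_n)$ is $o(r_n)$. Then
\[
\frac1{|B(x_n,\varrho_n)|}\int_{B(x_n,\varrho_n)}u(t_n,x)\,dx\longrightarrow\Gamma(s)\qquad\text{in probability.}
\]
\end{cor}

Such radii always exist by \eqref{e_slow}. The corollary says that the average of $u$ takes the value $m$ where
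\begin{equation}\label{e_level}
u_0(x)=\exp\big\{-t+t\Lambda_t+t\delta_t\,(s_m+o(1))\big\},\qquad s_m=\log\frac{-\log(1-m)}{d!\,v_d}.
\end{equation}
This is the counterpart of \eqref{e_periodic}. As an example, let $u_0(x)=(1+|x|)^{-\alpha}$, for which one may take $\varrho_n=|x_n|/2$. The averaged level $m$ lies at
\[
|x|=\exp\Big\{\frac1\alpha\Big(t-t\Lambda_t-\frac{2c_*}{d^2}\,\frac{(s_m+o(1))\,t}{(\log t)^{1+2/d}}\Big)\Big\}.
\]
The ratio of the positions of two averaged levels therefore tends to infinity faster than any power of $t$, whereas in a periodic medium it converges to a constant.

\begin{cor}\label{p_time}
Assume \eqref{e_V}, \eqref{e_f} and \eqref{e_slow}, and write $\beta=-\log u_0(x)$. As $\beta\to\infty$,
\[
\frac1{\beta\delta_\beta}\Big(T(x)-\frac{\beta}{1-\Lambda_\beta}\Big)\longrightarrow\cT(0)\qquad\text{in law.}
\]
\end{cor}

\begin{rem}
The centering $\Lambda_t$ is a deterministic quantile. We know its leading term explicitly, but we do not have an explicit expansion to precision $\delta_t$. Our limits are in law or in probability, and they do not describe the interface of a saturated ball at the unit scale.
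\end{rem}

\subsubsection*{Related work}

The closest results on \eqref{e_kpp} are those of \cite{HamelRoques,Henderson,LXZ} described above. Work on random media has concentrated on localized or steep data. In one dimension, the front then has a deterministic speed \cite{GF} and, under suitable hypotheses, Gaussian fluctuations \cite{Nolen,CD}. Engl\"ander \cite{Englander} studied branching Brownian motion in the patch model above, and found the correction of order $t/(\log t)^{2/d}$ in the growth of its total mass.

The first order behavior of $\lambda((0,L)^d)$ and of $\log Z_t$ for Poissonian obstacles is classical. It rests on the work of Donsker and Varadhan \cite{DV} and of Sznitman \cite{SznitmanBook}. The exponent $\mu$, and the idea of balancing the eigenvalue of a clearing against the cost of reaching it, are due to Sznitman. Our Lemma~\ref{p_lifshitz} is a version of the classical Lifshitz estimate, and its proof is a coarse graining in the spirit of \cite{DV,Bolthausen,SznitmanBook}. Sznitman \cite{SznitmanFluct} identified the scale of the fluctuations in dimension one and obtained bounds in higher dimensions. Limit laws for one dimensional ground states go back to \cite{GMS}. For lattice models, Germinet and Klopp \cite{GK} studied edge statistics after unfolding by the density of states, and \cite{DX,DFSX} describe the localization of a walk conditioned to survive among obstacles. To our knowledge, Theorems~\ref{p_eigenvalue} and~\ref{p_survival} are new for $d\ge2$, and the results on \eqref{e_kpp} are new in every dimension.

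Poisson variational problems like \eqref{e_limit} are familiar from the parabolic Anderson model with potentials unbounded from above \cite{KLMS,BK,BKS}. They also govern the ``lilypad'' limit of branching random walks in a Pareto environment \cite{OR}. There the relevant islands are small, and the tail of the single site distribution provides the regularity of the eigenvalue distribution. Here the islands are large, and this regularity is what has to be proved.

\subsubsection*{Plan of the paper}

In Section~\ref{s_spreading} we assume Theorem~\ref{p_eigenvalue} and express $T$ and $Z_t$ through the eigenvalues of concentric balls. In Section~\ref{s_eigenvalue} we prove Theorem~\ref{p_eigenvalue}. The only result of Section~\ref{s_spreading} used there is Lemma~\ref{p_decay}, which is elementary. Section~\ref{s_convergence} completes the proofs of the remaining statements above, and Section~\ref{s_mu} establishes the properties of $\mu$.

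\subsubsection*{Notation}

We write $\PP,\E$ for the law of the medium, and $\bE_y$ for the expectation over $X$ started at $y$. We abbreviate $\int_0^\tau V(X_{\tau'})d\tau'$ to $\int_0^\tau V$. The exit time from $D$ is $\sigma_D$, and $\sigma_\rho$ is the exit time from $B_\rho=B(0,\rho)$. Positive constants $c,C$ may change from line to line. They do not depend on $\omega$ or on the parameter that tends to its limit.

\section{Spreading from the best clearing}\label{s_spreading}

In this section $t\to\infty$, and we write $r=r(t)$ and $\Lambda=\Lambda_t$. Note that $\mu r/t=\delta_t\sim\delta_r$. For $\rho>0$ and $1/\epsilon\in\N$, let
\[
\xi(\rho)=\frac{\lambda(B_{\rho r})-\Lambda}{\delta_t},\qquad J_\epsilon=\min\big\{\xi(\rho)+\rho:\ \rho=\epsilon,2\epsilon,\dots,1/\epsilon\big\}.
\]
We allow $u_0$ and $f$ to depend on $t$, with fixed constants in \eqref{e_f} and \eqref{e_slow}, so that the origin can be placed anywhere.

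\begin{prop}\label{p_reduction}
Suppose that $s(t,0)\to s\in\R$. Let $Y_t$ be either
\[
\frac{T(0)-t}{\mu r}+s\qquad\text{or}\qquad-\frac{\log Z_t+t\Lambda}{\mu r}.
\]
Then $\lim_{\epsilon\to0}\limsup_{t\to\infty}\PP(|Y_t-J_\epsilon|>\eta)=0$ for every $\eta>0$.
\end{prop}

The proof uses two lemmas. The first describes crossings at zero energy. Let $G_\rho(y)=\bE_y\exp\{-\int_0^{\sigma_\rho}V\}$.

\begin{lem}\label{p_mu}
The limit \eqref{e_mu} exists, with $0<\mu\le\sqrt{W(0)}$. For each $\epsilon>0$ there is a constant $A$ such that, almost surely, for all large $\rho$ and all $|z|\le\rho$,
\[
G_\rho(0)\le e^{-(\mu-\epsilon)\rho}\qquad\text{and}\qquad\bE_0\Big[e^{-\int_0^{H_z}V};\,H_z\le A\rho\Big]\ge e^{-(\mu+\epsilon)\rho}.
\]
\end{lem}

The second says that a crossing is hardly cheaper at a small positive energy, even one very close to the principal eigenvalue.

\begin{lem}\label{p_crossing}
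Fix $\epsilon\in(0,1)$. With probability tending to one, for all $\rho\le2t$ and all $E\le\min\{2\Lambda,\lambda(B_\rho)-1/t\}$,
\[
\bE_0\,e^{-\int_0^{\sigma_\rho}(V-E)}\le e^{(\log t)^C}G_\rho(0)^{1-\epsilon}.
\]
\end{lem}

These are proved in Sections~\ref{s_mu} and~\ref{ss_crossing}, respectively. We also use three standard facts. First, the $L^2$--$L^\infty$ bound for the heat semigroup and the spectral theorem give
\begin{equation}\label{e_semigroup}
\bE_y\Big[e^{-\int_0^\tau V};\,\tau<\sigma_D\Big]\le C(1+|D|)e^{-E\tau}\qquad\text{if }E\le\min\{\lambda(D),1\}.
\end{equation}
Second, suppose that $D$ is a ball or a cube with $\lambda(D)\le1$. Let $\phi\ge0$ be its principal eigenfunction, extended by zero and normalized by $\max\phi=\phi(z)=1$. Since $-\Delta\phi\le\phi$, the mean value inequality gives
\begin{equation}\label{e_meanvalue}
\int_{B(z,1)}\phi\ge\int_{B(z,1)}\phi^2\ge c.
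\end{equation}
Third, for $m,m'\in(0,1)$ there is a constant $C$ such that, for $\tau\ge1$,
\begin{equation}\label{e_spread}
u(\tau,x)\ge m\quad\Longrightarrow\quad u(\tau',y)\ge m'\ \text{ whenever }\tau'\ge\tau+C(1+|x-y|).
\end{equation}
This follows from the Harnack inequality and the spreading theorem of Aronson and Weinberger \cite{AW} for the reaction $c_0u(1-u)$. By \eqref{e_slow}, $u(\tau,x)\le Cu_0(x)$ for $\tau\le1$, so the restriction $\tau\ge1$ is harmless where $u_0$ is small.

Fix $K\ge1$, and then a small $\epsilon<1/(8K+4)$. We work on the event that
\begin{equation}\label{e_good}
\xi(1)\le K,\qquad \xi(\rho)\ge-K-\frac\rho2\ \text{ for all }\rho\le\frac{2t}r,\qquad\lambda(B_{\epsilon r})\le2\Lambda,
\end{equation}
that the bounds in Lemma~\ref{p_mu} hold for all radii at least $\epsilon r$, and that the conclusion of Lemma~\ref{p_crossing} holds. By Theorem~\ref{p_eigenvalue}, the $\limsup$ as $t\to\infty$ of the probability of the complement tends to zero as $K\to\infty$, uniformly in $\epsilon$. On this event, $|J_\epsilon|\le K+1$, and any minimizing $\rho$ satisfies $\rho\le4K+2$ and $|\xi(\rho)|\le3K+1$. It suffices to show that $|Y_t-J_\epsilon|\le C_K\epsilon+o(1)$ there, where $C_K$ does not depend on $\epsilon$ and $o(1)$ tends to zero in probability.

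\subsection{An upper bound}

Let $t'=t+O(r)$. We claim that
\begin{equation}\label{e_upper}
\log\bE_0\Big[e^{\epsilon|X_{t'}|-\int_0^{t'}V}\Big]\le-t'\Lambda-\mu r(J_\epsilon-C_K\epsilon)+o(r).
\end{equation}
Let $I_k$ be the contribution of the paths with $\max_{[0,t']}|X|\in[k\epsilon r,(k+1)\epsilon r)$. By Lemma~\ref{p_mu}, the terms with $k\epsilon r>t$ have sum at most $e^{-\mu t/2}$, which is negligible.

For the other terms, set $\rho=(k+1)\epsilon$ and $E=\lambda(B_{\rho r})-1/t$. We apply the strong Markov property at $\sigma_{k\epsilon r}$, then \eqref{e_semigroup} in $B_{\rho r}$, and then Lemmas~\ref{p_crossing} and~\ref{p_mu}. This gives
\[
I_k\le t^Ce^{\epsilon\rho r-Et'}\,\bE_0\,e^{-\int_0^{\sigma_{k\epsilon r}}(V-E)}
\le\exp\big\{\epsilon\rho r-Et'-(1-\epsilon)(\mu-\epsilon)k\epsilon r+o(r)\big\}.
\]
Since $0\le\lambda(B_{\rho r})\le2\Lambda\to0$, we have $Et'=t'\Lambda+\mu r\xi(\rho)+o(r)$, uniformly in $k$. Hence
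\[
\log I_k\le-t'\Lambda-\mu r\big[\xi(\rho)+(1-C\epsilon)\rho-C\epsilon\big]+o(r).
\]
If $\rho\le8K+4$, the bracket is at least $J_\epsilon-C_K\epsilon$. If $\rho>8K+4$ and $C\epsilon\le1/4$, then \eqref{e_good} bounds it below by $-K+\rho/4-C\epsilon\ge J_\epsilon-C\epsilon$. There are fewer than $t$ such terms, so \eqref{e_upper} follows.

Taking $t'=t$ gives the required upper bound on $Z_t$. For $u$, the Feynman-Kac formula, \eqref{e_f} and \eqref{e_slow} give
\[
u(t',0)\le e^{C_\epsilon}u_0(0)\,e^{t'}\,\bE_0\Big[e^{\epsilon|X_{t'}|-\int_0^{t'}V}\Big].
\]
Recall that $\log u_0(0)=-(1-\Lambda)t+\mu rs+o(r)$. With $t'=t+\mu r(J_\epsilon-s-(C_K+1)\epsilon)$, we find $u(t',0)\le e^{-\epsilon\mu r+o(r)}$. Then \eqref{e_spread} yields $T(0)\ge t'-C$, as required.

\subsection{A lower bound}

Let $\rho$ attain the minimum in $J_\epsilon$. Let $\lambda=\lambda(B_{\rho r})$, and let $\phi$ and $z$ be as in \eqref{e_meanvalue} for $D=B_{\rho r}$. Write $S_\tau$ for the semigroup of $\Delta-V$ on $\R^d$. Then $S_\tau\phi\ge e^{-\lambda\tau}\phi$. By \eqref{e_meanvalue}, it follows that $S_\tau\phi\ge ce^{-\lambda\tau}$ on the closed ball $\overline B(z,1)$ for $\tau\ge1$. The strong Markov property at $H_z$ and Lemma~\ref{p_mu} now give
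\begin{equation}\label{e_lower}
S_\tau\phi(0)\ge c\,e^{-\lambda\tau-(\mu+\epsilon)\rho r}\qquad\text{for }\tau\ge t_2:=A\rho r+1.
\end{equation}
Since $Z_t\ge S_t\phi(0)$ and $\lambda t=t\Lambda+\mu r\xi(\rho)$, this is the required lower bound on $Z_t$.

For $u$, saturation prevents us from using \eqref{e_lower} directly. Instead, we let the population leave the best clearing while it is still very small, and complete its growth in a clearing near the origin. Let
\[
\beta=-\log\inf_{B_{\rho r}}u_0=(1-\Lambda)t-\mu rs+o(r),\qquad t_1=\frac{\beta-(A\rho+2)r}{1-\lambda}.
\]
Since $\lambda\to0$ and $\xi(\rho)$ is bounded,
\begin{equation}\label{e_t1}
t_1+t_2=\frac\beta{1-\lambda}-2r+o(r)=t+\mu r(\xi(\rho)-s)-2r+o(r).
\end{equation}
Define
\[
w(\tau)=e^{-\beta+(1-\lambda)\tau}\phi\quad\text{for }\tau\le t_1,\qquad w(\tau)=e^{\tau-t_1}S_{\tau-t_1}w(t_1)\quad\text{for }t_1\le\tau\le t_1+t_2.
\]
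Then $w$ is a sub-solution of $w_\tau=\Delta w+(1-V)w$, with $w(0)\le u_0$ and $w\le e^{-r}$. Since $Me^{-\gamma r}\le1/t$, \eqref{e_f} shows that $e^{-\tau/t}w$ is a sub-solution of \eqref{e_kpp}. Therefore \eqref{e_lower} implies
\[
u(t_1+t_2,0)\ge e^{-\Theta},\qquad\text{where }\ \Theta=(2+(\mu+\epsilon)\rho)r+o(r).
\]

Almost surely, $V$ vanishes on some ball whose principal eigenvalue for $-\Delta$ is $\epsilon/4$. Let $\psi$ be the corresponding eigenfunction, with maximum one. By the Harnack inequality, $u(t_1+t_2+1,\cdot)\ge c_\omega e^{-\Theta}\psi$, where the law of $c_\omega>0$ does not depend on $t$. The function $c_\omega e^{-\Theta+(1-\epsilon/2)\tau}\psi$ is a sub-solution of \eqref{e_kpp} until its maximum reaches the constant $\min\{1/2,(\epsilon/4M)^{1/\gamma}\}$. At that time we apply \eqref{e_spread}, and obtain
\[
T(0)\le t_1+t_2+(1+\epsilon)\Theta+C_\omega,
\]
where the law of $C_\omega<\infty$ does not depend on $t$ either. By \eqref{e_t1}, the right side is at most $t+\mu r(J_\epsilon-s+C_K\epsilon)+o(r)$. This proves Proposition~\ref{p_reduction}.

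\subsection{Controlling the crossings}\label{ss_crossing}

We first isolate the regions where $V$ is too weak. Let $h=a_0/\sqrt d$, let $b\in h\N$ with $b\ge1$, and let $\vartheta\in(0,1/2)$. Divide each cube of the grid $b\Z^d$ into cells of side $h$. We call the cube \emph{sparse} if the proportion of its cells that contain a point of $\omega$ is less than $\vartheta$. Distinct cubes are sparse independently. A union bound over the set of occupied cells gives
\begin{equation}\label{e_sparse}
\PP(\text{a given cube is sparse})\le\exp\big\{-(\nu-C\vartheta\log(1/\vartheta))b^d\big\}.
\end{equation}
In a cube that is not sparse, $V\ge w_0$ on a proportion at least $\vartheta$ of the volume. Except in the proof of Lemma~\ref{p_lifshitz}, we fix $\vartheta$ so small that the right side of \eqref{e_sparse} is at most $e^{-\nu b^d/2}$. Let $U$ be the indicator function of the union of the sparse cubes, and let $\tilde V=V+U$.

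\begin{lem}\label{p_decay}
There are $c_1,C>0$, independent of $b$ and $\omega$, such that, if $E\le c_1/b^2$ and $D\supset B(y,\varrho)$ is bounded and open, then
\[
\bE_y\,e^{-\int_0^{\sigma_D}(\tilde V-E)}\le Ce^{-c_1\varrho/b}.
\]
\end{lem}

\begin{proof}
In every cube, $\tilde V\ge w_0$ on a proportion at least $\vartheta$ of the volume. The Gaussian lower bound on the heat kernel therefore shows that $\int_0^{b^2}\min\{\tilde V,1\}$ has mean at least $cb^2$, from any starting point. This variable is at most $b^2$, so it exceeds $cb^2/2$ with probability at least $c/2$. By the Markov property, there is $c'>0$ such that $\bE_y\exp\{-\int_0^{nb^2}\tilde V\}\le e^{-c'n}$ for all $y$ and $n$. Summing over the events $\{nb^2\le\sigma_D<(n+1)b^2\}$ gives
\[
\bE_y\exp\Big\{-\int_0^{\sigma_D}\tilde V+\frac{c'\sigma_D}{2b^2}\Big\}\le C.
\]
We also have $\bE_y\exp\{-c'\sigma_D/(4b^2)\}\le Ce^{-c\varrho/b}$. The Cauchy-Schwarz inequality gives the claim for $E\le c'/(8b^2)$.
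\end{proof}

\begin{proof}[Proof of Lemma~\ref{p_crossing}]
Take $b$ of order $(\log t)^{1/d}$, with a constant so small that $2\Lambda/\epsilon\le c_1/b^2$. Let $\varrho_k=(\log t)^{3k}$. A given cube is sparse with probability at most $t^{-c}$. We may therefore fix $n$ so large that, with probability tending to one, every ball of radius $\varrho_{2n+2}$ centered in $B_{2t}$ meets at most $n$ sparse cubes. We work on this event.

Write $G=G_\rho$ and $F(y)=\bE_y\exp\{-\int_0^{\sigma_\rho}(V-E)\}$. Then $(-\Delta+V-E)F=0$ in $B_\rho$ and $F=1$ on the boundary. Integrating \eqref{e_semigroup} in time shows that, for every ball $D\subset B_\rho$, the Dirichlet resolvent $(-\Delta+V-E)^{-1}$ has norm at most $t^C$ on $L^\infty(D)$. In particular $F\le t^C$. Let
\[
N=\max_{\overline{B_\rho}}\,F/G^{1-\epsilon}.
\]

Suppose that $\dist(y,\partial B_\rho)>\varrho_{2n+2}$. Each sparse cube meets at most two of the annuli $\{\varrho_k\le|z-y|\le\varrho_{k+1}\}$ with $1\le k\le2n+1$, so one of them meets no sparse cube. For this $k$, let $D=B(y,\varrho_{k+1})$. Let $\tilde F$ solve $(-\Delta+\tilde V-E)\tilde F=0$ in $D$, with $\tilde F=F$ on $\partial D$. Then $(-\Delta+V-E)(F-\tilde F)=U\tilde F$ in $D$, and the right side vanishes outside $B(y,\varrho_k)$. Hence
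\[
F(y)\le t^C\sup_{B(y,\varrho_k)}\tilde F.
\]
For $y'\in B(y,\varrho_k)$, H\"older's inequality and Lemma~\ref{p_decay} give
\[
\begin{split}
\tilde F(y')&\le N\,\bE_{y'}\Big[e^{-\int_0^{\sigma_D}(\tilde V-E)}G(X_{\sigma_D})^{1-\epsilon}\Big]\\
&\le N\Big(\bE_{y'}\Big[e^{-\int_0^{\sigma_D}V}G(X_{\sigma_D})\Big]\Big)^{1-\epsilon}\Big(\bE_{y'}\,e^{-\int_0^{\sigma_D}(\tilde V-E/\epsilon)}\Big)^{\epsilon}
\le CN\,G(y')^{1-\epsilon}e^{-\epsilon c_1\varrho_{k+1}/(2b)}.
\end{split}
\]
By the Harnack inequality, $G(y')\le e^{C\varrho_k}G(y)$. Since $\varrho_{k+1}/b\ge c(\log t)^2\varrho_k$ and $\varrho_k\ge\log t$, we conclude that $F(y)/G(y)^{1-\epsilon}\le N/2$ for large $t$.

The maximum $N$ is thus attained within distance $\varrho_{2n+2}$ of $\partial B_\rho$. There $G\ge e^{-\varrho_{2n+2}}$, because $V\le1$. It follows that $N\le t^Ce^{\varrho_{2n+2}}$, which proves the lemma.
\end{proof}

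\section{Characterization of the principal eigenvalue}\label{s_eigenvalue}

We now prove Theorem~\ref{p_eigenvalue}. For a small energy $E>0$, let
\[
R=R(E)=\sqrt{\lambda_d/E},\qquad\Phi=\Phi(E)=\nu v_dR^d,\qquad\delta(E)=\frac1{|\Phi'(E)|}=\frac{2E}{d\Phi}.
\]
Thus $R$ is the radius of a clearing with eigenvalue $E$, and $e^{-\Phi}$ is roughly its probability. Let $Q_\ell$ be the centered open cube of side $\ell$, and set
\[
p(E,\ell)=\PP(\lambda(Q_\ell)\le E),\qquad\kappa=\frac1{100d}.
\]
The heart of the matter is the following ratio limit theorem.

\begin{prop}\label{p_ratio}
Let $E\to0$ and $\ell=R^{1+2\kappa+o(1)}$. Then, for every $s\in\R$,
\[
\frac{p(E+s\delta(E),\ell)}{p(E,\ell)}\longrightarrow e^s.
\]
\end{prop}

We need two lemmas. The first is a rough estimate of $p$. We write $\PP_{\nu'}$ when the intensity is changed to $\nu'$.

\begin{lem}\label{p_lifshitz}
Uniformly for $\nu'\in[\nu/2,2\nu]$ and $3R\le\ell\le R^2$,
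\[
\log\PP_{\nu'}(\lambda(Q_\ell)\le E)=-\nu'v_dR^d+O(R^{d-1/8}).
\]
The same estimate holds with $V/2$ in place of $V$.
\end{lem}

The second says that a small eigenvalue comes from a small cube. Let $\ell_0=R^{1+\kappa}$ and $\epsilon_E=\exp(-R^{\kappa/2})$. Let $\mathcal C_E$ be the family of open cubes of side $\ell_0$ with centers in $(\ell_0/4)\Z^d$.

\begin{lem}\label{p_localization}
For small $E$ and $Q'\in\mathcal C_E$, there is an event ``$Q'$ is bad'', of probability at most $e^{-2\Phi}$, with the following property. If $D$ is a ball or a cube with $\lambda(D)\le E$, then some $Q'\in\mathcal C_E$ that meets $D$ is bad or satisfies $\lambda(Q')\le\lambda(D)+\epsilon_E$. Moreover, if $\ell=R^{1+2\kappa+o(1)}$, then
\begin{equation}\label{e_active}
\PP\big(Q'\text{ is bad or }\lambda(Q')\le E+\epsilon_E\big)\le C(\ell_0/\ell)^d\,p(E+\epsilon_E,\ell).
\end{equation}
\end{lem}

We first deduce Proposition~\ref{p_ratio} and Theorem~\ref{p_eigenvalue}, and then prove the lemmas.

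\subsection{Dilating the medium}

A dilation changes four things: the energy, the intensity, the shape of the obstacles, and the size of the cube. We will see that only the first two matter.

\begin{proof}[Proof of Proposition~\ref{p_ratio}]
Write $\delta=\delta(E)$. It suffices to prove that, for every $s\in\R$, there is an error $o(\delta)$ for which
\begin{equation}\label{e_onesided}
p(E+s\delta+o(\delta),\ell)\ge(e^s-o(1))\,p(E,\ell).
\end{equation}
Indeed, by monotonicity in $E$, this shows that the $\liminf$ of the ratio is at least $e^s$. Applying that bound at the energy $E+s\delta$, with $-s-\eta$ in place of $s$, and letting $\eta\downarrow0$, shows that the $\limsup$ is at most $e^s$. Set
\[
\alpha=1+\frac s{d\Phi},\qquad\nu'=\nu\alpha^{-d},\qquad\zeta=R^{-1/32},\qquad\mathcal O=\{\lambda(Q_\ell)\le E\}.
\]

\emph{Step 1: the intensity.} The event $\mathcal O$ depends only on the points of $\omega$ in the $a_1$-neighborhood of $Q_\ell$. Let $n$ be their number, and let $S\le R^{d+1/40}$ be the volume of this neighborhood. By the formula for the density of one Poisson process with respect to another,
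\[
\psi(\theta):=\log\E\big[e^{\theta(n-\nu S)};\mathcal O\big]=\log\PP_{\nu e^\theta}(\mathcal O)+\nu S(e^\theta-1-\theta).
\]
The function $\psi$ is convex. With $\theta_0=R^{-1/16}$, Lemma~\ref{p_lifshitz} gives
\[
\psi(\pm\theta_0)-\psi(0)=\mp\theta_0\Phi+O(R^{d-1/8+1/40})=\mp\theta_0\Phi(1+o(1)).
\]
Convexity then yields $\psi(\theta)-\psi(0)=-\theta\Phi(1+o(1))$, uniformly for $|\theta|\le\theta_0$. We take $\theta=-d\log\alpha$, so that $\theta\Phi\to-s$ and $S\theta^2\to0$. The result is
\begin{equation}\label{e_intensity}
\PP_{\nu'}(\mathcal O)=(e^s+o(1))\,p(E,\ell).
\end{equation}

\emph{Step 2: the shape of the obstacles.} Let $V^\alpha(x)=\alpha^{-2}W(\dist(x,\omega)/\alpha)$. We claim that, for every configuration and every $\phi\in H^1_0(Q_\ell)$,
\begin{equation}\label{e_form}
\int(V^\alpha-V)\phi^2\le CR^{-d}\int\big(\zeta^{-1}V\phi^2+\zeta|\nabla\phi|^2\big).
\end{equation}
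If $\alpha\le1$, this follows from $V^\alpha\le\alpha^{-2}V$. Let $\alpha>1$, and take $\phi$ smooth. The Voronoi cell of $z\in\omega$ is star-shaped about $z$, and $\dist(x,\omega)=|x-z|$ in it. Consider a ray from $z$ in a direction $e$, of length $\varrho$ within the cell. Set $g(\tau)=\tau^d\phi(z+\tau e)^2$. Since $g(0)=0$, for $0<q\le a_1$ we have
\[
\int_{q\wedge\varrho}^{\alpha q\wedge\varrho}g(\tau)\frac{d\tau}\tau\le\log\alpha\int_0^{\alpha q\wedge\varrho}|g'|\,d\tau\le C(\alpha-1)\int_0^{\alpha q\wedge\varrho}\big(\phi^2+|\phi||\nabla\phi|\big)\tau^{d-1}d\tau.
\]
We integrate over $e$, sum over $z$, and write $W$ as a superposition of the functions $\1_{[0,q)}$. With $\hat V=\alpha^2V^\alpha\le1$, this gives
\[
0\le\int(\hat V-V)\phi^2\le CR^{-d}\int\hat V\big(\phi^2+|\phi||\nabla\phi|\big)\le CR^{-d}\int\big(\zeta^{-1}\hat V\phi^2+\zeta|\nabla\phi|^2\big).
\]
Since $R^{-d}\zeta^{-1}\to0$, the part $\hat V-V$ of $\hat V$ on the right can be absorbed into the left. As $V^\alpha\le\hat V$, this proves \eqref{e_form}.

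We now use that the leading term in Lemma~\ref{p_lifshitz} does not see the strength of the obstacles. We indicate the potential by a subscript. By that lemma,
\[
\PP_{\nu'}\big(\lambda_{V/2}(Q_\ell)\le(1-\zeta^2)E\big)\le\exp\{-\Phi-cR^{d-1/16}\}=o\big(\PP_{\nu'}(\mathcal O)\big).
\]
Suppose that $\mathcal O$ occurs and this event does not. Let $\phi$ be the principal eigenfunction for $V$ in $Q_\ell$, with $\|\phi\|_2=1$. Using it as a test function for $V/2$ gives
\[
\frac12\int V\phi^2\le\lambda_V(Q_\ell)-\lambda_{V/2}(Q_\ell)\le\zeta^2E.
\]
Also $\int|\nabla\phi|^2\le E$. Using $\phi$ as a test function for $V^\alpha$, we deduce from \eqref{e_form} that
\[
\lambda_{V^\alpha}(Q_\ell)\le E':=E+CR^{-d}\zeta E=E+o(\delta).
\]
Together with \eqref{e_intensity}, this shows that
\begin{equation}\label{e_shape}
\PP_{\nu'}\big(\lambda_{V^\alpha}(Q_\ell)\le E'\big)\ge(e^s-o(1))\,p(E,\ell).
\end{equation}

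\emph{Step 3: the energy.} If $\omega$ has intensity $\nu'$, then $\omega/\alpha$ has intensity $\nu$. The change of variables $x=\alpha x'$ turns $-\Delta+V^\alpha$ into $\alpha^{-2}(-\Delta+W(\dist(x',\omega/\alpha)))$. The left side of \eqref{e_shape} therefore equals $p(E'',\ell/\alpha)$, where
\[
E''=\alpha^2E'=E+s\delta+o(\delta).
\]

\emph{Step 4: the size of the cube.} Apply Lemma~\ref{p_localization} at the energy $E''$, with $D=Q_{\ell/\alpha}$. At most $C(\ell/\ell_0)^d$ cubes of $\mathcal C_{E''}$ meet $D$. By Lemma~\ref{p_lifshitz}, the probability that one of them is bad is $o(p(E'',\ell))$. Only $o((\ell/\ell_0)^d)$ of them are not contained in $Q_\ell$, and we estimate these by \eqref{e_active}. The remaining cubes satisfy $\lambda(Q_\ell)\le\lambda(Q')$. Hence
\[
p(E'',\ell/\alpha)\le(1+o(1))\,p(E''+\epsilon_{E''},\ell).
\]
Since $\epsilon_{E''}=o(\delta)$, this proves \eqref{e_onesided}.
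\end{proof}

\subsection{The Poisson limit}

\begin{proof}[Proof of Theorem~\ref{p_eigenvalue}]
Let $\ell=(\log L)^{(1+2\kappa)/d}$ and $E_L=\inf\{E:p(E,\ell)\ge(\ell/L)^d\}$. Lemma~\ref{p_lifshitz} gives $\Phi(E_L)\sim d\log L$. Consequently $E_L\sim c_*(\log L)^{-2/d}$ and $\delta(E_L)\sim\delta_L$. For every $\eta>0$ we have $p(E_L-\eta\delta_L,\ell)<(\ell/L)^d\le p(E_L,\ell)$. Proposition~\ref{p_ratio} therefore yields
\begin{equation}\label{e_mean}
p(E_L+s\delta_L,\ell)\sim e^s(\ell/L)^d\qquad\text{for every }s\in\R.
\end{equation}
The cubes $Q^z=z+Q_\ell$, for $z\in(\ell+2a_1)\Z^d$, have independent and identically distributed eigenvalues. By \eqref{e_mean} and the Poisson approximation of rare independent events, the points
\[
\Big(\frac zL,\ \frac{\lambda(Q^z)-E_L}{\delta_L}\Big)
\]
converge in law, as a point process on $\R^d\times[-\infty,\infty)$, to $\{(y_i,s_i)\}$.

Let $D$ be a ball or a cube. Clearly $\lambda(LD)\le\min\{\lambda(Q^z):Q^z\subset LD\}$. For the converse, fix $s$ and apply Lemma~\ref{p_localization} with $E=E_L+s\delta_L$. The probability that some cube of $\mathcal C_E$ meeting $LD$ is bad is at most $CL^de^{-2\Phi(E)}$, which tends to zero. At most $C(L/\ell_0)^d(\ell_0/\ell)$ of these cubes are not contained in any $Q^z$. By \eqref{e_active} and \eqref{e_mean}, the probability that one of the latter has eigenvalue at most $E+\epsilon_E$ is $O(\ell_0/\ell)$. So, with probability tending to one, either $\lambda(LD)>E_L+s\delta_L$, or
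\[
\lambda(LD)\ge\min\{\lambda(Q^z):Q^z\cap LD\ne\emptyset\}-o(\delta_L).
\]
Since $s$ is arbitrary and $|\partial D|=0$, the joint convergence in the theorem follows, with $E_L$ in place of $\Lambda(L)$. In particular,
\[
\PP\big(\lambda((0,L)^d)\le E_L+s\delta_L\big)\to1-\exp(-e^s),
\]
and hence $\Lambda(L)=E_L+o(\delta_L)$.

It remains to prove \eqref{e_tight}. The function $\delta(E)$ is increasing. Thus Proposition~\ref{p_ratio} implies that, for large $L$, we have $p(E-\delta_L,\ell)\le e^{-1/2}p(E,\ell)$ for all $E\in[E_L/2,E_L+\delta_L]$. We iterate this, and use Lemma~\ref{p_localization} with a union bound. For integers $k\ge1$ and $0\le j\le E_L/(2\delta_L)$, we obtain
\[
\PP\big(\lambda(B_{kL})\le E_L-j\delta_L\big)\le Ck^d(L/\ell)^d\,p(E_L-(j-1)\delta_L,\ell)\le Ck^de^{-j/2}.
\]
Since $E_L/\delta_L\ge c\log L$, the left side is at most $Ck^d(e^{-j/2}+L^{-c})$ for every $j\ge0$. Taking $j=\lfloor K+k/3\rfloor-1$ and summing over $k\le1+(\log L)^A$ gives \eqref{e_tight}.
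\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{p_lifshitz}]
If $B_{R+a_1}$ contains no point of $\omega$, then $\lambda(Q_\ell)\le E$. This gives the lower bound.

For the upper bound, use the sparse cubes of Section~\ref{ss_crossing} with $b\sim R^{1/2}$ and $\vartheta=R^{-1/2}$. Let $\Sigma$ be the union of the sparse cubes that meet $Q_\ell$. Suppose that $\lambda(Q_\ell)\le E$, and let $\phi\ge0$ be the eigenfunction, extended by zero, with $\|\phi\|_2=1$. In a cube $Q$ of the grid that is not sparse, we compare $\phi$ with its mean by the Poincar\'e inequality, and estimate the mean on the set where $V\ge w_0$. This gives
\[
\int_Q\phi^2\le\frac C\vartheta\int_Q\big(b^2|\nabla\phi|^2+V\phi^2\big).
\]
Summing over these cubes, we find $\int_{\Sigma^c}\phi^2\le CR^{3/2}E\le CR^{-1/2}$. We claim that
\begin{equation}\label{e_volume}
|\Sigma|\ge v_dR^d(1-CR^{-1/8}).
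\end{equation}
We may assume that $|\Sigma|\le v_dR^d$. With $\theta=R^{-d/2-1/8}$, we have
\[
|\{\phi>\theta\}|\le|\Sigma|+CR^{d-1/4}\qquad\text{and}\qquad\int(\phi-\theta)_+^2\ge\int_\Sigma(\phi^2-2\theta\phi)\ge1-CR^{-1/8}.
\]
The Faber-Krahn inequality, applied to $(\phi-\theta)_+$, gives
\[
\frac{\lambda_d}{R^2}=E\ge\lambda_d\Big(\frac{v_d}{|\{\phi>\theta\}|}\Big)^{2/d}(1-CR^{-1/8}),
\]
and \eqref{e_volume} follows.

Thus there are at least $k=\lceil v_dR^d(1-CR^{-1/8})/b^d\rceil$ sparse cubes among the at most $CR^{2d}$ cubes that meet $Q_\ell$. Note that $k\le CR^{d/2}$. By \eqref{e_sparse}, this has probability at most
\[
\exp\big\{Ck\log R-kb^d(\nu'-CR^{-1/2}\log R)\big\}\le\exp\big\{-\nu'v_dR^d+CR^{d-1/8}\big\}.
\]
Replacing $V$ by $V/2$ changes only the constants.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{p_localization}]
Take $b$ of order $R$, with a constant so small that $E\le c_1/b^2$. Call $Q'$ bad if it meets more than $n$ sparse cubes. This has probability at most $(CR^{\kappa d}e^{-\nu b^d/2})^n$, which is at most $e^{-2\Phi}$ if $n$ is a large enough constant.

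Let $\phi$ be the principal eigenfunction of $D$, with $\max\phi=\phi(z)=1$. Choose $Q'\in\mathcal C_E$ containing $B(z,\ell_0/4)$, and suppose that it is not bad. Since $b\ll\ell_0$, this ball contains an annulus $\{\varrho\le|x-z|\le\varrho+3\varrho'\}$ that meets no sparse cube, with $\varrho\ge1$ and $\varrho'\ge c\ell_0$. If $x$ is in the middle third of the annulus, then $V=\tilde V$ on $B(x,\varrho')$. The Feynman-Kac formula in $B(x,\varrho')\cap D$ and Lemma~\ref{p_decay} give $\phi(x)\le Ce^{-cR^\kappa}$.

Let $\chi$ be a cutoff function that passes from $1$ to $0$ across the middle third, with $|\nabla\chi|\le1$. Then
\[
\int|\nabla(\chi\phi)|^2+V(\chi\phi)^2=\lambda(D)\int(\chi\phi)^2+\int|\nabla\chi|^2\phi^2.
\]
By \eqref{e_meanvalue}, we conclude that $\lambda(Q')\le\lambda(D)+C\ell_0^de^{-cR^\kappa}\le\lambda(D)+\epsilon_E$.

Finally, let $p_0=p(E+\epsilon_E,\ell_0)$. By Lemma~\ref{p_lifshitz}, the left side of \eqref{e_active} is at most $2p_0$, and $p_0$ is smaller than any power of $1/R$. The cube $Q_\ell$ contains $k\ge c(\ell/\ell_0)^d$ cubes of side $\ell_0$ with independent eigenvalues. Hence $p(E+\epsilon_E,\ell)\ge1-(1-p_0)^k\ge kp_0/2$, which proves \eqref{e_active}.
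\end{proof}

\begin{rem}\label{r_additive}
For $V(x)=\sum_{z\in\omega}W(|x-z|)$, only Step 2 in the proof of Proposition~\ref{p_ratio} changes. We apply the inequality along rays to each summand, without Voronoi cells. The bound $\hat V\le1$ is replaced by $\hat V\le C\log R$ on $Q_\ell$, which holds with probability tending to one. It also holds with conditional probability tending to one given $\mathcal O$, by the Harris-FKG inequality, since both events are decreasing in $\omega$. This introduces a factor $\log R$ in \eqref{e_form}, and we still have $E'=E+o(\delta)$.
\end{rem}

\section{Convergence to the nucleation model}\label{s_convergence}

\begin{proof}[Proof of Theorems~\ref{p_survival} and~\ref{p_main}]
By stationarity, we may translate $x_n$ to the origin. Fix finitely many points $y$. By \eqref{e_slow}, $s(t_n,r_ny)\to s$ for each of them. Let $J_\epsilon(y)$ be defined like $J_\epsilon$, using balls centered at $r_ny$. Theorem~\ref{p_eigenvalue} with $L=r_n$ shows that these variables converge jointly in law to
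\[
\min_{\rho=\epsilon,2\epsilon,\dots,1/\epsilon}\Big(\rho+\min\{s_i:|y_i-y|<\rho\}\Big).
\]
As $\epsilon\to0$, this converges almost surely to $\cT(y)$. Proposition~\ref{p_reduction}, applied at each of the points $r_ny$, now gives both Theorem~\ref{p_survival} and \eqref{e_main_time}.

Let $\tau_n(y)$ be the left side of \eqref{e_main_time}. By \eqref{e_spread}, on every compact set,
\[
|\tau_n(y)-\tau_n(y')|\le C|y-y'|+C/r_n.
\]
Thus $\tau_n$ is uniformly within $o(1)$ of a $C$-Lipschitz field, and the latter converges to $\cT-s$ in law for the uniform topology. For each $\eta>0$, \eqref{e_spread} also gives
\[
\big|u(t_n,r_ny)-\1_{\{\tau_n(y)\le0\}}\big|\le\eta\qquad\text{whenever }|\tau_n(y)|\ge C_\eta/r_n.
\]
By \eqref{e_gompertz} and Fubini's theorem, the set $\{\cT=s\}$ almost surely has Lebesgue measure zero. The continuous mapping theorem yields \eqref{e_main_profile}.
\end{proof}

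\begin{proof}[Proof of Corollary~\ref{p_average}]
Fix $K$, and let $\overline u_n(x)$ be the mean of $u(t_n,\cdot)$ over $B(x,Kr_n)$. The means of $u(t_n,\cdot)$ and of $\overline u_n$ over $B(x_n,\varrho_n)$ differ by $O(Kr_n/\varrho_n)$. Every sequence $x_n'\in B(x_n,\varrho_n)$ satisfies $s(t_n,x_n')\to s$. Hence \eqref{e_main_profile} gives
\[
\lim_{n\to\infty}\ \sup_{x\in B(x_n,\varrho_n)}\E\,|\overline u_n(x)-\Gamma(s)|=\E\,\Big|\frac1{|B_K|}\int_{B_K}\1_{\{\cT(y)\le s\}}dy-\Gamma(s)\Big|.
\]
The Poisson process is ergodic under translations in $y$. By the mean ergodic theorem, the right side tends to zero as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{p_time}]
Let $t=\beta/(1-\Lambda_\beta)$. Then $t/\beta\to1$ and $r(t)/r(\beta)\to1$. Applying Theorem~\ref{p_eigenvalue} to the cubes $(0,1\pm\eta)^d$ gives
\[
\frac{\Lambda((1\pm\eta)L)-\Lambda(L)}{\delta_L}\to-d\log(1\pm\eta).
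\]
Since $\Lambda(\cdot)$ is non-increasing, it follows that $s(t,x)=(\Lambda_\beta-\Lambda_t)/\delta_t\to0$. The claim is now \eqref{e_main_time} with $y=0$.
\end{proof}

\section{Existence of the Lyapunov exponent}\label{s_mu}

Sznitman's shape theorem \cite[Chapter 5]{SznitmanBook} is stated for additive potentials. We include the argument for \eqref{e_V}, which is short because $V$ is bounded.

\begin{proof}[Proof of Lemma~\ref{p_mu}]
For $\theta\in[0,1]$, let
\[
e_\theta(x,z)=\bE_x\Big[e^{-\int_0^{H_z}(V+\theta)};\,H_z<\infty\Big],\qquad g_\theta(x,z)=-\log\inf_{|x'-x|\le1}e_\theta(x',z).
\]
By the strong Markov property, $g_\theta$ satisfies the triangle inequality. Since $V$ is bounded, $0\le g_\theta(x,z)\le C(1+|x-z|)$. For $|z|\ge3$, the Harnack inequality gives $g_\theta(0,z)=-\log e_\theta(0,z)+O(1)$. For each unit vector $e$, Kingman's subadditive ergodic theorem shows that, almost surely,
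\[
\frac{g_\theta(0,ne)}n\to\mu_\theta:=\inf_{n\ge3}\frac{\E g_\theta(0,ne)}n.
\]
By isotropy, $\mu_\theta$ does not depend on $e$. The triangle inequality gives $|g_\theta(0,z)-g_\theta(0,z')|\le C(1+|z-z'|)$, so the convergence is uniform in the direction. This proves \eqref{e_mu} with $\mu=\mu_0$. The bound $\mu\le\sqrt{W(0)}$ follows from $V\le W(0)$. By Dini's theorem, $g_\theta(0,ne)\downarrow g_0(0,ne)$ as $\theta\downarrow0$. Exchanging the two infima shows that $\mu_\theta\downarrow\mu$.

To see that $\mu>0$, consider the balls $B(X_{\sigma_{ka_0}},a_0/2)$ for $1\le k\le\rho/a_0-1$. They are disjoint. Given the path, each contains a point of $\omega$ independently, with a fixed probability $q>0$, and in that case $V\ge w_0$ on it. The times that $X$ takes to leave these balls after $\sigma_{ka_0}$ are independent copies of $\sigma_{a_0/2}$. Therefore
\[
\E G_\rho(0)\le\big(1-q+q\,\bE_0e^{-w_0\sigma_{a_0/2}}\big)^{\lfloor\rho/a_0\rfloor-1}\le Ce^{-c\rho}.
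\]
Since $e_0(0,z)\le G_{|z|-1}(0)$, Jensen's inequality gives $\mu\ge c$.

Covering $\partial B_\rho$ by $C\rho^{d-1}$ unit balls and using \eqref{e_mu} proves the upper bound on $G_\rho(0)$. For the last claim, choose $\theta>0$ with $\mu_\theta<\mu+\epsilon/2$, and let $A=(\mu+\epsilon)/\theta$. For large $\rho$ and $|z|\le\rho$,
\[
\bE_0\Big[e^{-\int_0^{H_z}V};\,H_z\le A\rho\Big]\ge e_\theta(0,z)-e^{-\theta A\rho}\ge e^{-(\mu+\epsilon/2)\rho}-e^{-(\mu+\epsilon)\rho}\ge e^{-(\mu+\epsilon)\rho}.\qedhere
\]
\end{proof}

\end{document}
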